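# Exact Linear Optimization from O(n log n) One-bit Comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exact minimization of an unknown real linear function over a known polytope, when each query returns one bit comparing the function's values at two points of the polytope. This is the classical linear decision tree model. For polytopes with vertices in $\{0,1\}^n$, the best general upper bound has been $\tilde O(n^2)$ queries. We prove that $O(n\log n)$ deterministic queries suffice, and that this is optimal. In particular, the traveling salesman problem on $N$ cities has linear decision trees of depth $O(N^2\log N)$. More generally, the optimal depth for any polytope with coordinates of polynomial bit length is the logarithm of its number of flags, up to a constant factor and an additive $O(n\log n)$. The algorithm regards the cost vector as a compressible signal and recovers it, approximately, from one-bit measurements.

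## 1 Introduction

Let $P\subset\mathbb R^n$ be a known polytope, and consider the problem

$$\underset{x\in P}{\text{minimize}}\quad f(x)=\langle w,x\rangle. \tag{1}$$

In combinatorial optimization, $P$ is the convex hull of a family $\mathcal F\subseteq\{0,1\}^n$ of tours, matchings, cuts or similar objects. We ask how many yes-or-no questions about the real costs $w$ are needed to solve (1) exactly.

**Definition 1.1.** The *comparison oracle* for $f$ takes $x,y\in P$ and returns $\mathcal C_f(x,y)=\operatorname{sign}(f(y)-f(x))$, where $\operatorname{sign}(0)=+1$.

If $x$ is interior to $P$ and $\xi>0$ is small, then

$$\mathcal C_f(x,x+\xi z)=\operatorname{sign}\langle \nabla f,z\rangle=\operatorname{sign}\langle w,z\rangle. \tag{2}$$

A deterministic comparison algorithm is therefore the same thing as a *linear decision tree*. Let $\operatorname{depth}(P)$ be the least worst-case number of queries with which such an algorithm finds an optimal vertex for every $w\in\mathbb R^n$. As usual in this model, computation between queries is free.

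Our starting point is an idea of Cai, McKenzie, Yin and Zhang [3]. They read (2) as a one-bit measurement of an unknown signal, the gradient. If the signal is compressible, few measurements reveal its direction, and an inexact direction is enough to drive a descent method. They assume compressibility and obtain approximate minimizers of smooth functions. We show that in (1) the polytope makes *every* gradient compressible, in a metric fine enough for exact optimization.

The remainder of this section fixes notation, discusses earlier work and states the results. Section 2 collects basic tools. Section 3 constructs the gradient estimator, and Section 4 turns an estimate into a descent step. Section 5 gives the algorithm. Lower bounds and applications follow in Sections 6 and 7, and Section 8 lists open questions. The proofs for Sections 4 and 5 are in Appendix A.

### 1.1 Assumptions and notation

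We assume that $P$ is full-dimensional, since otherwise we can work in its affine hull, and that $n\ge2$. Faces are nonempty, and $P$ is a face of itself. For a face $F$, let $L_F=\operatorname{span}(F-F)$. For an affine function $\phi$, let $\phi[y]$ be its linear part evaluated at $y$, and let $\operatorname{osc}_F\phi=\max_F\phi-\min_F\phi$. The Euclidean norm is $|\cdot|$.

**Definition 1.2 (Flags).** A *flag* of $F$ is a chain of faces of $F$ with one face of each dimension $0,\dots,\dim F$. The number of flags is $\operatorname{fl}(F)$. Note that $\operatorname{fl}(P)\ge(n+1)!$.

**Definition 1.3 (Profiles).** A *profile* of $F$ is an affine function on $F$ with minimum $0$ and maximum $1$. The distance between two profiles at scale $t\in(0,1]$ is

$$d_t(h,h')=\max_{x\in F}\left|\ln\frac{h(x)+t}{h'(x)+t}\right|.$$

This is a version of Thompson's metric [18]. It satisfies

$$d_1\le\ln2,\qquad d_t\le d_{t/2}\le2d_t. \tag{3}$$

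If $f$ is not constant on $F$, its *true profile* on $F$ is $r=(f-\min_Ff)/\operatorname{osc}_Ff$. This plays the role of the normalized gradient.

**Definition 1.4 (Condition number).** A *facet profile* is a profile of $P$ that vanishes on a facet. Let $1/\kappa$ be the smallest positive value of a facet profile at a vertex. Put $K=(n+1)\kappa+1$.

If the vertices are rational with bit length $n^{O(1)}$, then $\log\kappa\le n^{O(1)}$ by Cramer's rule. Table 1 lists our parameters. The absolute constants $\eta\le1/2$ and $C_0\ge1$ are fixed in Appendix A.2.

**Table 1: Parameters.**

| Notation | Definition | Role |
|---|---|---|
| $A$ | $150\sqrt n$ | distortion of a chart |
| $Q$ | $\sqrt n/\eta$ | slack in a norm test |
| $\Delta$ | $1/(100n)$ | accuracy of the estimator |
| $\delta$ | $\Delta/(8A^2Q)$ | radius of a cluster |
| $\varepsilon$ | $\delta/A^3$ | accuracy of the net |
| $\ell$ | $\lceil C_0\ln(K\operatorname{fl}(P))\rceil$ | bound on budget doublings |
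| $\theta$ | largest power of $2$ at most $\varepsilon Q^{-\ell-3}/(48K^3)$ | gap between scales |
| $\rho$ | $\theta^{2n+1}$ | finest scale |

For a profile $r$ of $F$, let $G(r)$ be the smallest face containing every vertex $v$ of $F$ with $r(v)\le\rho^2$.

### 1.2 Prior work

Yao and Rivest [21] studied linear decision trees for polyhedral problems and proved lower bounds logarithmic in the number of faces. Meyer auf der Heide [16] found trees of polynomial depth for knapsack, and Kolinek [12] did so for the traveling salesman problem. Better bounds came from point location in hyperplane arrangements [15, 6, 11, 10], applied to the hyperplanes $\langle w,x-y\rangle=0$ for $x,y\in\mathcal F$.

To our knowledge, the best general bound for 0/1 polytopes is $O(n\log n\log|\mathcal F|)$, which follows from Kane, Lovett and Moran [11]. It is $\tilde O(n^2)$ in general and $\tilde O(N^3)$ for tours on $N$ cities. Cohen-Addad et al. [4] obtain $O(n\log^2n\log|\mathcal F|)$ with a weaker oracle that compares only members of $\mathcal F$. Fox and Woodruff [8] solve weighted minimum cut in polynomial time with that oracle.

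The general bounds have two limitations.

1. They leave a factor of about $n$ between the upper and lower bounds for 0/1 polytopes.
2. Better point location cannot close this gap. Locating $w$ in the arrangement sorts all of $\mathcal F$. For $\mathcal F=\{0,1\}^n$ there are $2^{\Omega(n^2)}$ possible orders, so sorting takes $\Omega(n^2)$ queries (see [5]).

### 1.3 Why is the gradient compressible?

A true profile is a nonnegative combination of at most $n$ fixed profiles, indexed by the faces in a flag. Such a sum has no cancellation. Rounding each coefficient multiplicatively therefore preserves the optimality gap of every solution multiplicatively. For a 0/1 polytope, the flag takes $O(n\log n)$ bits to specify. Each coefficient takes $O(\log n)$ bits, down to scale $2^{-\operatorname{poly}(n)}$. A related link between flags and volume growth in the Hilbert metric appears in Vernicos and Walsh [20].

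Two tasks remain. We must learn this short description at a constant number of queries per bit, and we must handle costs spread over an unbounded range of scales.

### 1.4 Our contributions

**Theorem (Main results, informally stated).** *Every polytope satisfies*

$$\tfrac12\ln\operatorname{fl}(P)-\tfrac12n\ln n\ \le\ \operatorname{depth}(P)\ \le\ O\big(\log\operatorname{fl}(P)+n\log\log(4\kappa)\big).$$

*The largest depth of a polytope with vertices in $\{0,\dots,U\}^n$ is $\Theta(n\log(nU))$. For 0/1 polytopes it is $\Theta(n\log n)$.*

Besides the viewpoint of [3], the proofs borrow weighted majority [13], backtracking in noisy search [7], double sampling [19] and barycentric spanners [1]. Random linear combinations were used to estimate magnitudes in [10]. Our treatment of widely separated scales is in the spirit of Frank and Tardos [9].

## 2 Preliminaries

### 2.1 One-bit measurements

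Let $g$ be uniform on the unit sphere of a Euclidean space of dimension at most $n$. We use two standard facts.

- **(P1)** The hyperplane $g^\perp$ separates two nonzero vectors at angle $\vartheta$ with probability $\vartheta/\pi$.
- **(P2)** For every vector $y$ and $0<a\le1$, we have $\mathbb P\big[|\langle g,y\rangle|<a|y|/\sqrt n\big]\le a$.

**Definition 2.1 (Norm test).** Let $M:\mathbb R^n\to\mathbb R^n$ be linear, let $z\in\mathbb R^n$, and let $g$ be a unit vector, called the *probe*. The norm test $(M,z)$ *passes* if $|\langle g,Mw\rangle|\le\langle w,z\rangle$. It is *blind* if $Q|\langle g,Mw\rangle|<|Mw|$.

A norm test takes two queries. Maps into a smaller space are padded with zeros. The definition gives:

- **(N1)** If $|Mw|\le\langle w,z\rangle$, the test passes.
- **(N2)** If the test passes and is not blind, then $|Mw|\le Q\langle w,z\rangle$.

### 2.2 Uniformly good probes

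As in uniform recovery for one-bit compressed sensing [17], one list of probes will serve all signals. We use the following form of Warren's theorem [14, Theorem 6.2.1]: if $m\ge n\ge2$, then $m$ polynomials of degree at most two on $\mathbb R^n$ have at most $(100m/n)^n$ sign patterns.

**Lemma 2.2.** *For each $\alpha\in(0,1)$ there is $\eta\in(0,1/2]$ with the following property. Let $T\ge2n/\alpha$, and fix at most $2^T$ sequences $(M_1,\dots,M_T)$ of linear maps. There are probes $g_1,\dots,g_T$ such that, for every one of these sequences and every $w$, fewer than $\alpha T$ of the pairs $(M_j,g_j)$ are blind.*

*Proof.* Take $\eta=1/R$ for a large integer $R$, and fix one sequence. Draw independent uniform probes $g_{j,l}$ for $j\le T$ and $l\le R$. Let $\mathcal E$ be the event that some $w$ makes at least $\alpha T$ of the pairs $(M_j,g_{j,1})$ blind. Blindness is an open condition, so $w$ may be taken rational.

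On $\mathcal E$, choose such a $w$ using only the first column of probes. By (P2) and Markov's inequality, with conditional probability at least $1/2$ the other columns contain at most $2T$ blind pairs. Hence $\mathbb P[\mathcal E]\le2\mathbb P[\mathcal E']$, where $\mathcal E'$ says that some $w$ has at least $\alpha T$ blind pairs in the first column and at most $3T$ overall.

By exchangeability, we may fix the array and replace its first column by an independent uniform choice from each row. Blindness is a quadratic inequality in $w$, so at most $(100RT/n)^n$ patterns occur. For a pattern with at most $3T$ blind pairs, the number of chosen blind pairs is a sum of independent indicators with mean at most $3T/R$. The Chernoff bound and $n\le\alpha T/2$ give

$$\mathbb P[\mathcal E]\le2\Big(\frac{100RT}{n}\Big)^n\Big(\frac{3e}{\alpha R}\Big)^{\alpha T}\le2\Big(\frac{300e^2}{\alpha}R^{-\alpha/2}\Big)^T.$$

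This is less than $2^{-T}$ when $R$ is large in terms of $\alpha$. A union bound over the sequences finishes the proof. ∎

### 2.3 Geometry of faces

**Lemma 2.3.** *Let $S$ be a nonempty set of vertices, $G$ the smallest face containing $S$, and $\phi$ an affine function on $G$.*

1. *If $y\in L_G\cap(P-P)$, then $|\phi[y]|\le K\operatorname{osc}_G\phi$.*
2. *If $\phi\ge0$ on $G$ and $\phi\le t$ on $S$, then $\phi\le Kt$ on $G$.*

*Proof.* Let $x_0$ be the average of a maximal affinely independent subset of $S$. A facet profile that vanishes on this subset vanishes on $S$, and hence on $G$. Every other facet profile is at least $1/((n+1)\kappa)=1/(K-1)$ at $x_0$. Therefore $x_0+y/(K-1)\in G$ for all $y\in L_G\cap(P-P)$, which proves Part 1.

For Part 2, take $y=x_0-x$ with $x\in G$. Nonnegativity of $\phi$ at $x_0+y/(K-1)$ gives $\phi(x)\le K\phi(x_0)\le Kt$. ∎

By John's theorem, a norm $\|\cdot\|$ on a space of dimension at most $n$ admits a linear isomorphism $B$ onto a Euclidean space with $\|\phi\|\le|B\phi|\le\sqrt n\|\phi\|$. Applying this to $\operatorname{osc}_F$, we fix for each face a linear map $M_F$ such that, for all $w$,

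$$\operatorname{osc}_Ff\le|M_Fw|\le\sqrt n\operatorname{osc}_Ff. \tag{4}$$

## 3 A one-bit profile estimator

Fix a face $F$ of positive dimension. We first build a weighted net for its profiles. We then show that one or two queries can always either penalize a constant fraction of the weight or test a candidate at the finest scale.

### 3.1 Quantifying compressibility

Define

$$\Gamma=\{0\}\cup\big\{e^{-j\varepsilon/4}:0\le j\le\lceil8\varepsilon^{-1}\ln(1/\rho)\rceil\big\},\qquad\Lambda=2|\Gamma|,$$

$$\Psi(F)=\ln\operatorname{fl}(F)+(\dim F)\ln\Lambda.$$

The potential $\Psi$ is nonnegative, and $\Psi(F)-\Psi(G)\ge\dim F-\dim G$ for faces $G\subseteq F$.

**Lemma 3.1.** *There is a finite set $\mathcal H$ of profiles of $F$, with positive weights $\omega$ of total at most $1$, such that every profile $r$ has some $h^\star\in\mathcal H$ with*

$$d_\rho(h^\star,r)\le\varepsilon,\qquad\ln\frac1{\omega(h^\star)}\le\Psi(F)-\Psi(G(r)).$$

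*Proof.* Each proper face $E$ of $F$ is the intersection of at most $n$ facets of $P$. Add their facet profiles, restrict the sum to $F$, and normalize. This gives a profile $\psi_E$ of $F$ that vanishes on $E$ and is at least $1/K$ at all other vertices.

Consider a chain $E_1\subset\dots\subset E_k\subset F$, where $k\ge1$ and each inclusion raises the dimension by one. For every nonzero $\lambda\in\Gamma^k$, put the normalization of $\sum_i\lambda_i\psi_{E_i}$ into $\mathcal H$ with weight

$$\frac{\operatorname{fl}(E_1)}{\operatorname{fl}(F)}\Lambda^{-k}.$$

Weights of coinciding profiles are added. For fixed $k$, the numbers $\operatorname{fl}(E_1)$ sum over all chains to $\operatorname{fl}(F)$. The total weight is thus at most $\sum_{k\ge1}2^{-k}=1$.

Now let $r$ be a profile with zero set $E$. Subtract the largest multiple of $\psi_E$ that leaves a nonnegative function. The zero set grows to a strictly larger face. Repeating this gives

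$$r=\sum_i\lambda_i\psi_{E_i},\qquad0\le\lambda_i\le1,$$

for a chain of at most $n$ proper faces.

Let $G=G(r)$. It is a proper face, since $r\le K\rho^2<1$ on it by Lemma 2.3. If $E_i\not\supseteq G$, then some vertex with $r(v)\le\rho^2$ lies outside $E_i$, so $\lambda_i\le K\rho^2$. Drop these terms and round the other coefficients down to $\Gamma$. The resulting function $\phi$ satisfies

$$e^{-\varepsilon/4}(r-nK\rho^2)\le\phi\le r.$$

Since $nK\rho\le\varepsilon/8$, we have $\phi+\rho\ge e^{-\varepsilon/2}(r+\rho)$ and $e^{-\varepsilon/2}\le\max_F\phi\le1$. Hence $h^\star=\phi/\max_F\phi$ satisfies $d_\rho(h^\star,r)\le\varepsilon$.

Finally, complete the remaining chain to one that starts at $G$, giving the added faces zero coefficients. This shows that $h^\star\in\mathcal H$ and that it has at least the stated weight. ∎

### 3.2 Quantifying the information in a measurement

The next lemma converts $d_t$ into a distance between directions, which one-bit measurements can detect.

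**Lemma 3.2 (Charts).** *For each profile $c$ and $t\in(0,1]$ there is a linear isomorphism $B$, from affine functions on $F$ modulo constants to $\mathbb R^{\dim F}$, with the following property. Write $u(h)=Bh/|Bh|$. For all profiles $h,h'$ with $d_t(h,c)\le1$,*

$$A^{-1}\min\{1,d_t(h,h')\}\le|u(h)-u(h')|\le A\,d_t(h,h').$$

*Proof.* For a profile $h$, define the norm

$$\|\phi\|_h=\min_{a\in\mathbb R}\max_{x\in F}\frac{|\phi(x)-a|}{h(x)+t}.$$

It satisfies $1/4\le\|h\|_h\le1$. Apply John's theorem to $\|\cdot\|_c$ to obtain $B$. If $d_t(h,c)\le1$, then

$$e^{-1}\|\phi\|_h\le|B\phi|\le e\sqrt n\|\phi\|_h.$$

Write $d=d_t(h,h')$. The upper bound is trivial when $d>1$. Otherwise $\|h'-h\|_h\le e^d-1\le2d$, so

$$|u(h)-u(h')|\le\frac{2|B(h'-h)|}{|Bh|}\le16e^2\sqrt n\,d\le Ad.$$

For the lower bound, put $\lambda=|Bh|/|Bh'|$ and $\beta=\|\lambda h'-h\|_h$. Then $\beta\le e^2\sqrt n\,|u(h)-u(h')|$. It suffices to prove $\min\{1,d\}\le20\beta$, and we may assume $\beta\le1/12$.

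Choose $a$ with $|\lambda h'-h-a|\le\beta(h+t)$ on $F$. Evaluating at a zero of $h$ gives $a\ge-\beta t$. Evaluating at a zero of $h'$ gives $a\le\beta t$. Thus

$$|\lambda h'-h|\le2\beta(h+t)\le4\beta.$$

Comparing maxima gives $|\lambda-1|\le4\beta$. Consequently $|\lambda(h'+t)-(h+t)|\le6\beta(h+t)$, and

$$d\le-\ln(1-6\beta)-\ln(1-4\beta)\le20\beta.\qquad∎$$

For the guarantees in the rest of this section, assume that $f$ is not constant on $F$, and let $r$ be its true profile. In any chart, $Bf$ is linear in $w$ and has direction $u(r)$.

Take the chart at $(c,t)$ and put $u_0=u(c)$. The *ball test* at $(c,t)$ is the norm test with

$$Mw=(I-u_0u_0^\top)Bf,\qquad\langle w,z\rangle=4A\delta\langle u_0,Bf\rangle.$$

**Lemma 3.3.** *If $d_t(r,c)\le2\delta$, the ball test passes. If it passes and is not blind, then $d_t(r,c)\le\Delta/2$.*

*Proof.* In the first case $|u(r)-u_0|\le2A\delta$. Hence $|Mw|\le2A\delta|Bf|$ and $\langle u_0,Bf\rangle\ge|Bf|/2$, and (N1) applies.

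In the second case, (N2) shows that the angle between $u(r)$ and $u_0$ is acute, with tangent at most $4AQ\delta$. Lemma 3.2 gives $\min\{1,d_t(r,c)\}\le4A^2Q\delta=\Delta/2$. ∎

Write $\mathcal B_t(c,a)=\{h\in\mathcal H:d_t(h,c)\le a\}$. When no small ball carries much weight, a single query splits the net.

**Lemma 3.4.** *Let $\nu$ be a probability measure on $\mathcal H$. Suppose that $\nu(\mathcal B_t(c,1))\ge1/2$ and that $\nu(\mathcal B_t(h,\delta))<1/48$ for all $h\in\mathcal H$. There are a query and sets $H_+,H_-\subseteq\mathcal H$, chosen without knowing $w$, such that:*

1. *both sets have measure at least $1/32$;*
2. *if some $h\in H_\pm$ satisfies $d_t(h,r)\le\varepsilon$, then the answer is $\pm1$.*

*Proof.* Use the chart at $(c,t)$. Condition $\nu$ on $S=\mathcal B_t(c,1)$, and let $\mu$ be the image of this measure under $u$. Put $\beta=\delta/(2A)$. By Lemma 3.2, profiles in $S$ whose images lie in one Euclidean ball of radius $\beta$ are within $d_t$-distance $\delta$ of each other. Every such ball therefore has $\mu$-measure at most $1/24$.

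Draw $u_1,u_2,u_3$ independently from $\mu$. Call the triple *separated* if $|u_i\pm u_j|>\beta$ for all $i\ne j$ and both signs. This has probability at least $3/4$, which in particular forces $\dim F\ge2$. Draw $g$ uniformly from the unit sphere of $u_1^\perp$.

The angles of a spherical triangle sum to at least $\pi$, also when it is degenerate. By symmetry and (P1), with probability at least $1/4$ the triple is separated and $g^\perp$ separates $u_2$ from $u_3$.

In a separated triple, the projections of $u_2$ and $u_3$ onto $u_1^\perp$ have length at least $\beta/2$. Put $\gamma=\beta/(32\sqrt n)$. By (P2), requiring also $|\langle g,u_2\rangle|\ge\gamma$ and $|\langle g,u_3\rangle|\ge\gamma$ loses probability at most $2/16$.

Since $(u_2,u_3)$ is independent of $g$, some fixed $g$ satisfies

$$2\,\mu\{u:\langle g,u\rangle\ge\gamma\}\;\mu\{u:\langle g,u\rangle\le-\gamma\}\ge1/8.$$

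Set $H_\pm=\{h\in S:\pm\langle g,u(h)\rangle\ge\gamma\}$, and query the sign of $\langle g,Bf\rangle$. Part 1 follows from the last display. For Part 2, Lemma 3.2 gives $|u(h)-u(r)|\le A\varepsilon<\gamma$. ∎

To *split at $(c,t)$* means to make this query, and then to halve the weights in $H_-$ if the answer is $+1$ and those in $H_+$ otherwise.

### 3.3 Quantifying the accuracy of the estimator

> **Algorithm 1: ProfileEst$(F,\ta)$**
>
> Start with the weights $\omega$ on $\mathcal H$. Perform $\tau$ rounds of Steps 1–4.
>
> 1. Let $\nu$ be the current weights, normalized. Among $c\in\mathcal H$ and $t\in\{1,\frac12,\dots,\rho\}$ with $\nu(\mathcal B_t(c,\delta))\ge1/48$, choose a pair with smallest $t$.
> 2. If there is no such pair, split at $(c,1)$ for any $c\in\mathcal H$.
> 3. Otherwise, if $t>\rho$ and $\nu(\mathcal B_t(c,\Delta))>1/2$, split at $(c,t/2)$.
> 4. In all other cases, run the ball test at $(c,t)$.
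>    - If it fails, halve the weights in $\mathcal B_t(c,\delta)$.
>    - If it passes and $t>\rho$, halve the weights outside $\mathcal B_t(c,\Delta)$.
>    - If it passes and $t=\rho$, record $c$ as a vote.
>
> **Output:** a vote within $d_\rho$-distance $\Delta$ of more than $\tau/2$ votes, or any member of $\mathcal H$ if there is none.

The hypotheses of Lemma 3.4 hold in Steps 2 and 3, by (3) and the minimality of $t$. The algorithm makes between $\tau$ and $2\tau$ queries.

**Theorem 3.5.** *Suppose that $\tau\ge800\big(\Psi(F)-\Psi(G(r))\big)$ and that at most $\tau/800$ of the tests in Algorithm 1 are blind. Then its output $h$ satisfies $d_\rho(h,r)\le3\Delta/2$.*

*Proof.* Take $h^\star$ from Lemma 3.1. It is within $\varepsilon$ of $r$ at every scale used. By Lemmas 3.3 and 3.4, its weight can be halved only in a round with a blind test.

Every round without a vote multiplies the total weight by at most $95/96$. If there are $m$ such rounds and $b$ blind tests, then

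$$\omega(h^\star)2^{-b}\le e^{-m/96}.$$

Hence $m\le96(\tau/800+\tau/800)=0.24\tau$.

It follows that more than $\tau/2$ votes come from tests that are not blind. All of these lie within $\Delta/2$ of $r$, so each qualifies as an output. Conversely, every qualifying vote lies within $\Delta$ of one of them. ∎

## 4 Inexact descent through faces

An estimate $h$ points to a smaller face that should contain the minimizers. Verifying this outright could cost $\dim F$ queries, which is too much to repeat $n$ times. We verify only the directions transverse to the smaller face and defer the rest.

Let $h$ be any profile of $F$. For $n+1\le i\le2n+1$, let $G_i$ be the smallest face containing all vertices of $F$ with $h\le\theta^i$. By Lemma 2.3, $h\le K\theta^i<1$ on $G_i$. These are $n+1$ nested proper faces, so $G_i=G_{i+1}$ for some $i\le2n$. Set $F'=G_i$ and $t=\theta^i$. Then

$$h\le K\theta t\ \text{ on }F',\qquad h>t\ \text{ at vertices of }F\text{ outside }F',\qquad\rho/\theta\le t\le\sqrt\rho. \tag{5}$$

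Choose vertices $p_0\in F'$ and $p_1\in F$ with $h(p_0)=0$ and $h(p_1)=1$. Define

$$\sigma=f(p_1)-f(p_0),\qquad\phi=f-f(p_0)-\sigma h,\qquad z'=\frac{t}{8K^2}(p_1-p_0).$$

For each vertex $v$ of $F$ outside $F'$, put $a_v=(v-p_0)/h(v)$. The images of these vectors span $L_F/L_{F'}$, which has dimension $k=\dim F-\dim F'$. Choose $v_1,\dots,v_k$ to maximize the absolute determinant of the images of $a_{v_1},\dots,a_{v_k}$.

The *descent checks* for $h$ are

$$\sigma>0,\qquad|\phi(v_j)|\le\frac{\sigma h(v_j)}{4n}\quad(1\le j\le k). \tag{6}$$

These are $2k+1$ linear queries. The checks, the face $F'$ and the vector $z'$ are all determined by $h$.

**Theorem 4.1.** *The construction above has the following properties.*

1. *If (6) holds and $\operatorname{osc}_{F'}f\le\langle w,z'\rangle$, then $F'$ contains every minimizer of $f$ on $F$, and*
$$\operatorname{osc}_Ff\le2\sigma,\qquad\operatorname{osc}_{F'}f\le\sqrt\rho\,\operatorname{osc}_Ff.$$
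2. *If $f$ has true profile $r$ on $F$ and $d_\rho(h,r)\le3\Delta/2$, then (6) holds, $G(r)\subseteq F'$, and*
$$|M_{F'}w|\le Q^{-\ell-2}\langle w,z'\rangle.$$

The proof is in Appendix A.1. The deferred condition $\operatorname{osc}_{F'}f\le\langle w,z'\rangle$ will be monitored by norm tests while the algorithm works on $F'$.

## 5 The proposed algorithm

Algorithm 2, which we call COFADE for **co**mparison-based **fa**ce **de**scent, alternates estimation and descent. It doubles its budget after each unsuccessful attempt. The initial call has $F=P$ and no vector $z$, and it skips the instructions that involve $z$.

> **Algorithm 2: COFADE$(F,z)$**
>
> For $i=0,1,2,\dots$, make the following *attempt* with budget $\tau=2^i$.
>
> 1. Run $\tau$ norm tests $(M_F,\,Q^{i-\ell-2}z)$, called *guard tests*. If one fails, return to the caller.
> 2. If $\dim F\le\tau$, use $2\dim F$ queries to decide whether $f$ is constant on $F$. If it is, stop the entire algorithm and **output** $F$.
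> 3. Let $h$ be the output of ProfileEst$(F,\tau)$. Construct $F'$, $z'$ and $k$ as in Section 4.
> 4. If $k\le\tau$, query (6) and the inequality $2\sigma\le\langle w,z\rangle$. If all of them hold, call COFADE$(F',z')$.

The $j$-th norm test of the whole execution uses the $j$-th probe of a fixed list. All other choices are fixed in advance, independently of the probes.

**Theorem 5.1.** *For every polytope $P$ there is a list of probes such that, for every $w\in\mathbb R^n$, Algorithm 2 outputs the face of all minimizers of (1) after*

$$O\big(\log\operatorname{fl}(P)+n\log\log(4\kappa)\big)$$

*queries. The implied constant is absolute.*

The proof, in Appendix A.2, charges work on a wrong face to blind tests. The work on correct faces telescopes to $O(\Psi(P))$.

**Remark 5.2.** Suppose, as in [3], that each answer is independently correct with probability at least $1/2+\delta_0$. If $T$ is the bound above, taking the majority of $O(\delta_0^{-2}\log(T/\zeta))$ repetitions of each query gives the exact answer with probability $1-\zeta$.

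## 6 Lower bounds

The face-counting bound below is that of Yao and Rivest [21]. We extend their argument to flags.

**Lemma 6.1.** *Let $\mathcal N\subset\mathbb R^n$ be a pointed, full-dimensional polyhedral cone. Suppose it is the union of $m$ cones, each defined by at most $T$ weak linear inequalities. Then $T\ge n$. Moreover, $\mathcal N$ has at most $m2^T$ nonzero faces and at most $mT^n$ chains of faces $\mathcal N_1\subset\dots\subset\mathcal N_n$ with $\dim\mathcal N_j=j$.*

*Proof.* Each of the $m$ cones is pointed, so $T\ge n$.

Given a chain, choose $w_j$ in the relative interior of $\mathcal N_j$. These vectors are linearly independent. One of the cones, say $C$, contains $\sum_{j\le n}\xi^jw_j$ for a sequence $\xi\downarrow0$. For each defining inequality $\langle a,\cdot\rangle\ge0$ of $C$, the first nonzero number among $\langle a,w_1\rangle,\dots,\langle a,w_n\rangle$ must then be positive.

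Hence $C$ contains every partial sum $\sum_{i\le j}\xi^iw_i$ for all small $\xi>0$. Thus $C\cap\mathcal N_j$ is a $j$-dimensional face of $C$, and it determines $\mathcal N_j$.

The cone $C$ has at most $2^T$ faces. It has at most $T^n$ such chains, because each step down makes one more inequality tight. Since every nonzero face of $\mathcal N$ belongs to a chain, both bounds follow. ∎

**Theorem 6.2.** *If $P$ has $m_P$ facets, then*

$$\operatorname{depth}(P)\ge\max\Big\{n,\ \tfrac12\log_2m_P,\ \tfrac12\ln\operatorname{fl}(P)-\tfrac12n\ln n\Big\}.$$

*Proof.* Consider a correct tree of depth $T$. The cost vectors for which a vertex $v$ is optimal form a pointed, full-dimensional cone. This cone is the union of the closures of the full-dimensional leaf regions labeled $v$.

Facets of $P$ correspond to extreme rays of these cones, and flags of $P$ correspond to the chains in Lemma 6.1. There are at most $2^T$ leaves, so $T\ge n$, $m_P\le4^T$ and $\operatorname{fl}(P)\le2^TT^n$. Finally, $T^n\le n^ne^T$. ∎

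**Corollary 6.3.** *If $\log\kappa\le n^{O(1)}$, then $\operatorname{depth}(P)+n\log n=\Theta(\log\operatorname{fl}(P))$.*

This follows from Theorems 5.1 and 6.2 and the bound $\operatorname{fl}(P)\ge(n+1)!$.

## 7 Applications

### 7.1 Combinatorial optimization

**Theorem 7.1.** *For every nonempty $\mathcal F\subseteq\{0,\dots,U\}^n$, a linear decision tree of depth $O(n\log(nU))$ finds all minimizers over $\mathcal F$ of any real linear objective. For every integer $U\ge1$, this is optimal in the worst case.*

*Proof.* Let $P=\operatorname{conv}\mathcal F$. If $P$ is not full-dimensional, project it onto $\dim P$ coordinates that parametrize its affine hull. The cases of dimension zero and one are trivial.

A facet is the zero set of a function $\det(x-v_1,v_2-v_1,\dots,v_n-v_1)$, where the $v_i$ are vertices. At any vertex this is an integer of absolute value at most $n!\,U^n$. Therefore $\kappa\le n!\,U^n$.

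Triangulate $P$ using its vertices. Each full-dimensional simplex has volume at least $1/n!$, so there are at most $n!\,U^n$ of them. The triangulation restricts to a triangulation of every face. Given a flag $F_0\subset\dots\subset F_n$, we can therefore choose, in order, simplices $S_0\subset\dots\subset S_n$ of the triangulation with $S_i\subseteq F_i$ and $\dim S_i=i$. They determine the flag. Hence

$$\operatorname{fl}(P)\le(n+1)!\,n!\,U^n,$$

and Theorem 5.1 gives the upper bound.

Bárány and Pór [2] proved that some full-dimensional 0/1 polytopes have at least $(cn/\log n)^{n/4}$ facets, for an absolute constant $c>0$. By Theorem 6.2, these require $\Omega(n\log n)$ queries. A product of $\lfloor n/2\rfloor$ copies of $\operatorname{conv}\{(j,j^2):j\in\mathbb Z,\ 0\le j\le\sqrt U\}$ has $U^{\Omega(n)}$ vertices. Each vertex needs its own leaf, so this polytope requires $\Omega(n\log U)$ queries. ∎

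The symmetric traveling salesman polytope on $N$ cities has dimension $N(N-3)/2$. Its linear decision tree complexity therefore lies between $N(N-3)/2$ and $O(N^2\log N)$. Likewise, minimum-weight perfect matching, Steiner tree and maximum cut on a known graph with $m$ real edge weights each take $O(m\log m)$ queries.

Many problems with the same costs can also be solved together.

**Corollary 7.2.** *For any nonempty families $\mathcal F_1,\dots,\mathcal F_q\subseteq\{0,1\}^n$, a total of $O(n\log(nq))$ linear queries finds a minimizer of $\langle w,\cdot\rangle$ in every family.*

*Proof.* Apply Theorem 7.1 to $\mathcal F_1+\dots+\mathcal F_q\subseteq\{0,\dots,q\}^n$. In any decomposition of a minimizer, each summand is optimal. ∎

For example, minimum cuts for all ordered pairs of terminals in a known digraph with $m$ arcs take $O(m\log m)$ linear queries altogether.

### 7.2 The polyhedral decision problem

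The problem of [21] is to decide, using affine tests, whether an unknown point $y$ lies in a known polyhedron.

**Corollary 7.3.** *Let $Y\subset\mathbb R^n$ be a full-dimensional polytope defined by any number of inequalities with integer coefficients of bit length $n^{O(1)}$. The optimal depth $T$ for deciding membership in $Y$ satisfies*

$$T+n\log n=\Theta(\log\operatorname{fl}(Y)).$$

*Proof.* Move the average of $n+1$ affinely independent vertices to the origin. Then $Y=\{y:\langle a_i,y\rangle\le1\ \forall i\}$, where the $a_i$ have polynomial bit length. Let $P\subset\mathbb R^{n+1}$ be the convex hull of $0$ and the points $(-a_i,1)$.

We have $y\in Y$ exactly when $0$ minimizes $\langle(y,1),\cdot\rangle$ on $P$. Since $P$ is a pyramid over a copy of the polar of $Y$, we have $\operatorname{fl}(P)=(n+2)\operatorname{fl}(Y)$. Theorem 5.1 gives the upper bound.

For the lower bound, $Y$ is the union of the closures of the full-dimensional accepting leaves. Lemma 6.1, applied to the cone over $Y\times\{1\}$, gives $\operatorname{fl}(Y)\le2^T(T+1)^{n+1}$. We conclude as in Theorem 6.2. ∎

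## 8 Conclusion

Viewing the cost vector as a compressible signal gives the optimal worst-case linear decision tree complexity of 0/1 linear optimization. Three questions are left open.

1. Our queries compare fractional points of $P$. Do $\tilde O(n)$ queries suffice in the model of [4], where only members of $\mathcal F$ may be compared?
2. Can the term $n\log\log(4\kappa)$ be removed, so that Corollary 6.3 holds for all real polytopes?
3. We prove no efficient running time. Can comparable queries be chosen in polynomial time, given an optimization oracle for $P$?

## Appendix A: Additional proofs

### A.1 Proofs for Section 4

*Proof of Theorem 4.1.* **Part 1.** By the hypothesis and (5), both $\operatorname{osc}_{F'}f$ and $\sigma\operatorname{osc}_{F'}h$ are at most $t\sigma/(8K^2)$. Hence

$$\operatorname{osc}_{F'}\phi\le\frac{t\sigma}{4K^2}.$$

Let $v$ be a vertex of $F$ outside $F'$. By Cramer's rule and the choice of $v_1,\dots,v_k$,

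$$a_v=\sum_{j=1}^kc_ja_{v_j}+y,\qquad|c_j|\le1,\quad y\in L_{F'}.$$

The vectors $a_v$ and $a_{v_j}$ lie in $t^{-1}(P-P)$, so $y\in(k+1)t^{-1}(P-P)$. Since $k+1\le K$, Lemma 2.3 gives

$$|\phi[y]|\le\frac{K^2}{t}\operatorname{osc}_{F'}\phi\le\frac\sigma4.$$

Because $\phi(p_0)=0$, the checks (6) say that $|\phi[a_{v_j}]|\le\sigma/(4n)$. Thus $|\phi[a_v]|\le\sigma/2$, which means that

$$0<\tfrac12\sigma h(v)\le f(v)-f(p_0)\le\tfrac32\sigma h(v).$$

No vertex outside $F'$ is therefore a minimizer, and

$$\operatorname{osc}_Ff\le\tfrac32\sigma+\operatorname{osc}_{F'}f\le2\sigma.$$

Finally, $\operatorname{osc}_{F'}f\le t\sigma\le\sqrt\rho\,\operatorname{osc}_Ff$.

**Part 2.** Put $s=\operatorname{osc}_Ff>0$. The hypothesis implies $|r-h|\le2\Delta(h+\rho)$ on $F$. For a vertex $v$ outside $F'$ we have $h(v)\ge\rho$, and so

$$|f(v)-f(p_0)-s\,h(v)|=s\,|r(v)-r(p_0)-h(v)|\le6\Delta s\,h(v).$$

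Taking $v=p_1$ gives $|\sigma-s|\le6\Delta s$. In particular $\sigma\ge s/2>0$. It follows that

$$|\phi(v)|\le12\Delta s\,h(v)\le24\Delta\sigma h(v)\le\frac{\sigma h(v)}{4n},$$

which proves (6).

A vertex with $r(v)\le\rho^2$ has $h(v)\le2(r(v)+\rho)\le4\rho\le t$. By (5) it lies in $F'$. Hence $G(r)\subseteq F'$.

On $F'$ we have $0\le r\le2h+\rho\le3K\theta t$. Therefore

$$\operatorname{osc}_{F'}f\le6K\theta t\sigma=48K^3\theta\langle w,z'\rangle\le Q^{-\ell-3}\langle w,z'\rangle.$$

The last claim follows from (4) and $Q\ge\sqrt n$. ∎

### A.2 Proofs for Section 5

**Constants and probes.** Put $C_1=2\cdot10^5$ and $\alpha=1/(2C_1)$. Take $\eta$ from Lemma 2.2, and set

$$T=\lceil4C_1\Psi(P)\rceil.$$

Since $\Psi(P)\ge n$, we have $T\ge2n/\alpha$.

The parameter $\ell$ is at least each of $n$, $\ln K$ and $\ln\operatorname{fl}(P)$. Table 1 then gives $\Lambda\le\ell^{O(1)}$. Consequently

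$$T=O(\ln\operatorname{fl}(P)+n\ln\ell)=O(\ell\ln\ell),$$

with constants independent of $C_0$. Fix $C_0$ large enough that $T\le2^\ell$. The inequalities

$$n\ln\ln\operatorname{fl}(P)\le n\ln n+\ln\operatorname{fl}(P),\qquad\operatorname{fl}(P)\ge(n+1)!$$

show that $T$ has the order claimed in Theorem 5.1.

The control flow of the algorithm depends only on the answers it has received. Thus each of the $2^T$ answer sequences determines the maps $M$ used in its norm tests, regardless of the probes. Pad each sequence of maps to length $T$ with zero maps, and choose the probes by Lemma 2.2. Then, for every $w$, fewer than $\alpha T$ tests are blind during the first $T$ queries.

Say that a call is *valid* if it is the initial call, or if its arguments satisfy $\operatorname{osc}_Ff\le\langle w,z\rangle$.

**Lemma A.1.** *Every ancestor of a valid call is valid. The face of a valid call contains all minimizers of (1). If the algorithm stops, its output is correct.*

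*Proof.* Suppose the call on $F'$ is valid and its parent works on $F$. Theorem 4.1(1) shows that $F'$ contains every minimizer on $F$, and that $\operatorname{osc}_Ff\le2\sigma$. Unless it is the initial call, the parent has checked that $2\sigma\le\langle w,z\rangle$. So the parent is valid, and the first two claims follow by induction.

The algorithm stops only on a face where $\operatorname{osc}_Ff=0$. Every call other than the initial one has $\langle w,z\rangle>0$, by its parent's check $\sigma>0$. The stopping call is therefore valid, and its face is exactly the set of minimizers. ∎

It remains to bound the number of queries. Fix $w$, and suppose that the algorithm has made $T$ queries and needs another. Freeze the execution at that point. Each call made so far has either returned or is still on the stack. We regard an attempt as begun as soon as the preceding attempt is completed.

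For a call $C$ that has completed an attempt, let $\tau_C$ be the budget of its last completed attempt. Let $b_C$ count the blind tests made by $C$ itself, including those in its runs of ProfileEst and excluding those of its descendants.

**Lemma A.2.** *Every such call, with face $F$, satisfies at least one of the following.*

1. *$\tau_C\le b_C$.*
2. *The call is valid and on the stack, $f$ is constant on $F$, and $\tau_C\le n$.*
3. *The call is valid and on the stack, $f$ has a true profile $r$ on $F$, and*
$$\tau_C\le800\big(\Psi(F)-\Psi(G(r))\big)+800\,b_C.$$

*Proof.* Write $\tau_C=2^i$. This attempt made at least $2^i$ queries, so $i\le\ell$.

Suppose first that $C$ is not the initial call. All $\tau_C$ guard tests of attempt $i$ passed. If all of them were blind, alternative 1 holds. Otherwise (N2) gives

$$|M_Fw|\le Q^{i-\ell-1}\langle w,z\rangle.$$

By (N1), all later guard tests of $C$ pass, so $C$ is still on the stack. Since $Q\ge2$, inequality (4) also gives

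$$2\operatorname{osc}_Ff\le\langle w,z\rangle. \tag{7}$$

We may therefore assume that $C$ is valid and on the stack, and that (7) holds unless $C$ is the initial call.

If $f$ is constant on $F$, then $\tau_C<\dim F$, since otherwise Step 2 would have stopped the algorithm. This gives alternative 2.

Otherwise, suppose the inequality in alternative 3 fails. By Theorem 3.5, the estimate in attempt $i$ satisfies $d_\rho(h,r)\le3\Delta/2$. By Theorem 4.1(2), the checks (6) hold, and

$$k\le\dim F-\dim G(r)\le\Psi(F)-\Psi(G(r))\le\tau_C.$$

The remaining check holds by (7), because $\sigma\le\operatorname{osc}_Ff$. Thus attempt $i$ calls COFADE$(F',z')$. By Theorem 4.1(2) and (N1), that call passes every guard test and never returns. This contradicts the completion of attempt $i$. ∎

*Proof of Theorem 5.1.* By Lemma A.1, it suffices to derive a contradiction from the frozen execution. Let $b<\alpha T$ be its number of blind tests.

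An attempt with budget $\tau$ makes at most $10\tau$ queries, excluding its recursive call. A call that returns during its first attempt makes two queries, which we charge to the parent's attempt. At most $n+1$ calls are on the stack. Those still in their first attempt cost at most $10(n+1)$ in total.

Every other call $C$ has begun attempts with budgets $1,2,\dots,2\tau_C$. Including the charges above, it costs at most $48\tau_C$. Therefore

$$T\le10(n+1)+48\sum_C\tau_C. \tag{8}$$

By Lemma A.1, the valid calls on the stack form an initial segment of the stack, with faces $P=F_0\supset F_1\supset\dots\supset F_m$. Only on the last of these can $f$ be constant, because making a recursive call requires $\sigma>0$. So at most one call falls under alternative 2 of Lemma A.2.

Let $r_j$ be the true profile on $F_j$, when it exists. If $j+4\le m$, four applications of Theorem 4.1(1) give

$$\operatorname{osc}_{F_{j+4}}f\le\rho^2\operatorname{osc}_{F_j}f.$$

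Since $F_{j+4}$ contains a minimizer, $r_j\le\rho^2$ on it. Hence $F_{j+4}\subseteq G(r_j)$. With the convention $\Psi(F_j)=0$ for $j>m$, we obtain

$$\sum_j\big(\Psi(F_j)-\Psi(G(r_j))\big)\le\sum_{j=0}^m\big(\Psi(F_j)-\Psi(F_{j+4})\big)\le4\Psi(P).$$

Lemma A.2 now gives

$$\sum_C\tau_C\le n+3200\,\Psi(P)+800\,b.$$

Substituting into (8) and using $2\le n\le\Psi(P)$,

$$T\le C_1\big(\Psi(P)+b\big)\le\frac T4+\frac T2.$$

This is a contradiction. Hence Algorithm 2 stops within $T$ queries for every $w\in\mathbb R^n$. ∎
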